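\documentclass[12pt]{amsart}

\usepackage{times}
\usepackage{amssymb}
\usepackage{enumitem}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{conjecture}[lemma]{Conjecture}

\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sym}{\mathfrak{S}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\bPhi}{\overline{\Phi}}
\newcommand{\bPsi}{\overline{\Psi}}
\newcommand{\bA}{\overline{A}}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\wt}{wt}

\title[Positivity of Goulden--Rattan polynomials]{Positivity and explicit
combinatorial interpretation of Goulden--Rattan character polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}

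\begin{document}

\begin{abstract}
We prove the conjecture of Goulden and Rattan that the Kerov character
polynomial $K_k$, with its leading term removed, has non-negative
coefficients in the quantities $C_2,C_3,\dots$. We give a cancellation-free
formula for these coefficients in terms of labeled forests, determine which
of them are non-zero, and show that their least common denominator in genus
$g$ is exactly $2\,(2g)!$.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Normalized characters}
Let $\lambda$ be a Young diagram with $N$ boxes and let $\chi^\lambda$ be the
corresponding irreducible character of the symmetric group $\Sym(N)$. This
paper concerns the \emph{normalized character} on a cycle,
$$ \Sigma_k^\lambda=N(N-1)\cdots(N-k+1)\,
\frac{\chi^\lambda\big((1,2,\dots,k)\big)}{\chi^\lambda(\mathrm{id})}, $$
which is declared to be zero for $k>N$. We keep $k$ fixed and ask how
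$\Sigma_k^\lambda$ depends on the shape of $\lambda$.

\subsection{Free cumulants}
Let $u_0,\dots,u_p$ be the contents of the boxes which can be added to
$\lambda$, and let $w_1,\dots,w_p$ be the contents of those which can be
removed. Put $H(z)=\prod_i(z-u_i)/\prod_i(z-w_i)$. The \emph{free cumulants}
$R_2,R_3,\dots$ of $\lambda$ are defined by the expansion at infinity
\begin{equation}
\label{eq:free}
z=H(z)+\sum_{i\geq 2}R_i\,H(z)^{1-i}.
\end{equation}
The degree of $R_i$ is by definition $i$.

\subsection{Kerov character polynomials}
Kerov discovered that $\Sigma_k^\lambda=K_k(R_2,R_3,\dots)$ for a polynomial
$K_k$ with integer coefficients which does not depend on $\lambda$; see Biane
\cite{Biane2003}. Its leading term is $R_{k+1}$, and its part of degree
$k+1-2g$ is said to have \emph{genus} $g$. Kerov conjectured that the
coefficients of $K_k$ are non-negative. This was proved by F\'eray
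\cite{Feray2009}, and the following explicit description was found soon
afterwards.

\begin{theorem}[Do\l\k{e}ga, F\'eray and \'Sniady \cite{DFS}]
\label{theo:DFS}
The coefficient of $R_2^{s_2}R_3^{s_3}\cdots$ in $K_k$ counts the triples
$(\sigma_1,\sigma_2,q)$ of the following kind. The permutations
$\sigma_1,\sigma_2\in\Sym(k)$ have product $(1,2,\dots,k)$, and $\sigma_1$ has
$\sum_i(i-1)s_i$ cycles. The function $q$ colors the cycles of $\sigma_2$, with
color $i$ used $s_i$ times. Each non-empty proper set $B$ of cycles of
$\sigma_2$ meets more than $\sum_{c\in B}(q(c)-1)$ cycles of $\sigma_1$.
\end{theorem}

\subsection{Goulden--Rattan polynomials}
Define $C_0=1$, $C_1=0$ and $C_2,C_3,\dots$ by
\begin{equation}
\label{eq:C}
C(t)=\sum_{m\geq 0}C_mt^m=\frac{1}{1-\sum_{i\geq 2}(i-1)R_it^i}.
\end{equation}
Each $C_m$ is a polynomial in free cumulants with non-negative coefficients,
homogeneous of degree $m$. The $C_m$ with $m\geq2$ freely generate
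$\Q[R_2,R_3,\dots]$, so there is a unique polynomial $L_k$, the
\emph{Goulden--Rattan polynomial}, with
$$ K_k-R_{k+1}=L_k(C_2,C_3,\dots). $$
We write $L_{k,g}$ for its part of genus $g$. For example
\cite{GouldenRattan},
\begin{align*}
L_3&=C_2, & L_4&=\tfrac52C_3, \\
L_5&=5C_4+8C_2, & L_6&=\tfrac{35}{4}C_5+42C_3,\\
L_7&=14C_6+\tfrac{469}{3}C_4+\tfrac{203}{3}C_2^2+180C_2.
\end{align*}

\begin{conjecture}[Goulden and Rattan \cite{GouldenRattan}]
\label{conj:GR}
All coefficients of all the polynomials $L_k$ are non-negative.
\end{conjecture}

Goulden and Rattan also observed that the denominators seem to be small,
without proposing a precise statement. In \cite{DFS} the conjecture is listed
as the first open problem, together with the question of a combinatorial
interpretation of the suitably rescaled coefficients.

Several special cases are known. The formula
\begin{equation}
\label{eq:genus-one}
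L_{k,1}=\frac{(k-1)k(k+1)}{24}\,C_{k-1}
\end{equation}
was conjectured by Biane \cite{Biane2003} and proved by \'Sniady
\cite{Sniady2006}. Goulden and Rattan \cite{GouldenRattan} gave a formula with
signs for every $L_{k,g}$, which was rederived by Biane \cite{Biane2006}. They
proved the conjecture in genus two and checked it for $k\leq 25$. The linear
coefficients are non-negative because $[C_m]L_k=\frac{1}{m-1}[R_m]K_k$.
Marciniak \cite{Marciniak} used Theorem \ref{theo:DFS} to treat the
coefficient of $C_2^2$. To our knowledge the conjecture has remained open in
each genus $g\geq3$.

\subsection{The main result: a cancellation-free formula for the coefficients}
\label{subsec:main}
We first describe the objects to be counted. Let
$$ r(y)=\left\lfloor y+\tfrac12\right\rfloor $$
be the integer nearest to $y$. Fix a finite set $V$ of \emph{vertices}, each
$v\in V$ having a positive integer \emph{length} $x_v$.

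For real $a,b>0$, an \emph{$(a,b)$-forest} is an unordered rooted forest on a
subset of $V$ of even cardinality (possibly empty), in which each vertex $v$
has a real \emph{position} $y_v>0$, such that:
\begin{enumerate}[label=(\alph*)]
\item \label{enum:child} if $v$ is a child of $u$, then $y_u<y_v<y_u+x_u$;
\item every root has position smaller than $\max(a,b)$;
\item every \emph{low} tree, that is, a tree whose root has position smaller
than $\min(a,b)$, has an even number of vertices.
\end{enumerate}
Its weight is $2^{\text{number of low trees}}\prod_v r(y_v+x_v)$, the product
running over the vertices of the forest.

For positive integers $x,x'$ put
\begin{equation}
\label{eq:omega}
\omega_{x,x'}(a,b)=
\begin{cases}
r(b) & \text{if } a<x' \text{ and } b<x<a+b,\\
2r(a+b-x')-r(b) & \text{if } a>x' \text{ and } a+b<x,\\
2r(a+b-x') & \text{if } a>x' \text{ and } x<a+b<x+x',\\
0&\text{otherwise.}
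\end{cases}
\end{equation}
This is a non-negative integer, since in the second case $a+b-x'>b$ and $r$ is
non-decreasing.

A \emph{block} consists of two numbers $a,b>0$, an $(a,b)$-forest, and either
one additional vertex $i$ (a block of the \emph{first kind}) or an ordered
pair $(i,j)$ of distinct additional vertices (a block of the \emph{second
kind}). Its weight is the weight of the forest multiplied by
$$ r(a)\,r(b)\,\one_{a+b<x_i}
\qquad\text{or}\qquad
r(a)\,\omega_{x_i,x_j}(a,b), $$
respectively.

A \emph{configuration} on $V$ is a sequence $\mathcal B=(B_0,\dots,B_p)$ of
blocks, $p\geq0$, such that $B_0$ is of the first kind, the others are of the
second kind, and each vertex of $V$ lies in exactly one block. Its weight
$\wt(\mathcal B)$ is the product of the weights of the blocks, so it is a
non-negative integer. The \emph{coordinates} of $\mathcal B$ are the numbers
$a,b$ of all the blocks and the positions of all the forest vertices. If
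$|V|=2g-1$, there are $2g$ coordinates. We call $\mathcal B$ \emph{discrete}
if they are odd multiples of $\frac1{16g}$ and their distances to the set
$\frac12\Z$ are pairwise different. Only finitely many discrete configurations
have non-zero weight.

\begin{theorem}[The main result]
\label{theo:main}
Let $k\geq1$, let $C_2^{s_2}C_3^{s_3}\cdots$ be a monomial, and put
$l=s_2+s_3+\cdots$. The coefficient of this monomial in $L_k$ is zero unless,
for some integer $g\geq1$,
\begin{equation}
\label{eq:support}
2s_2+3s_3+\cdots=k+1-2g\qquad\text{and}\qquad 1\leq l\leq 2g-1.
\end{equation}
If \eqref{eq:support} holds, put $s_0=2g-1-l$, and let $V$ consist of $s_m$
vertices of length $m+1$ for each $m\in\{0,2,3,\dots\}$. Then the coefficient
is strictly positive and equals
$$ \frac{1}{k\;16^g\,(2g)!\;s_0!\,s_2!\,s_3!\cdots}\;
\sum_{\mathcal B}\wt(\mathcal B), $$
where $\mathcal B$ runs over the discrete configurations on $V$. In
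particular, Conjecture \ref{conj:GR} is true.
\end{theorem}

\subsection{Denominators}
The prefactor in Theorem \ref{theo:main} overstates the denominators. The
following result gives their exact size.

\begin{theorem}
\label{theo:denominators}
Let $g\geq1$. For every $k$, the polynomial $2\,(2g)!\,L_{k,g}$ has integer
coefficients. For infinitely many $k$, some coefficient of $L_{k,g}$, written
in lowest terms, has denominator exactly $2\,(2g)!$.
\end{theorem}

A bound which depends only on $g$ is implicit in the polynomiality results of
Do\l\k{e}ga and \'Sniady \cite{DolegaSniady}; the point here is its exact
value.

\subsection{Idea of the proof: paths and their reflections}
By \eqref{eq:free} and \eqref{eq:C}, the series $H$ solves the differential
equation $H'=C(1/H)$. This change of variables also underlies
\cite{GouldenRattan,Biane2006}. We use it to write $kL_k$ as an integral over
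paths which climb at unit speed and jump down by integers, a jump from height
$y$ having weight $r(y)$. The only source of signs is then the jumps made
below zero.

Paths which stay above zero have a generating series $\Phi$ whose logarithm
counts trees. (The trees are the splitting trees of probability theory, whose
coding by such paths is due to Geiger and Kersting \cite{GeigerKersting}; see
also Lambert \cite{Lambert}.) The function $r$ is odd, so paths below zero are
governed by the series $\bPhi$ obtained from $\Phi$ by changing the signs of
all the variables. In the product $\Phi(a)\bPhi(b)$ the low trees of odd size
cancel, and the symmetrization of this product has no signs left. We express
the integral over all paths as $J/(1-D)$, where $J$ and $D$ are integrals of
this symmetrization against non-negative weights. Theorem \ref{theo:DFS} is
not used.

\subsection{Applications of the main result}
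Theorem \ref{theo:main} gives a new proof of the non-negativity of Kerov
polynomials. It is also the strongest possible statement of its type. Indeed,
by \eqref{eq:genus-one}, if all the $L_k$ have non-negative coefficients in
some family of homogeneous generators, then so do all the $C_m$, and
positivity in that family is a consequence of Theorem \ref{theo:main}.

One such family was introduced by Lassalle, who defined $Q_2,Q_3,\dots$ by
$C(t)=\exp\sum_m Q_mt^m$. We obtain the following.

\begin{corollary}[{Conjecture 5 of Lassalle \cite{Lassalle}}]
The polynomial $K_k-R_{k+1}$ has non-negative coefficients in
$Q_2,Q_3,\dots$.
\end{corollary}

The theorem also bounds each of the numbers of Theorem \ref{theo:DFS} from
below in terms of a linear coefficient.

\begin{corollary}
If $d=2s_2+3s_3+\cdots$ satisfies $2\leq d\leq k-1$, then
$$ [R_2^{s_2}R_3^{s_3}\cdots]K_k\;\geq\;
\frac{(s_2+s_3+\cdots)!}{d-1}\prod_{i\geq2}\frac{(i-1)^{s_i}}{s_i!}
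\;\cdot\;[R_d]K_k. $$
\end{corollary}
\begin{proof}
Keep only the term $\frac{1}{d-1}\big([R_d]K_k\big)\,C_d$ of $L_k$ and expand
it by \eqref{eq:C}. The other terms contribute non-negatively.
\end{proof}

\subsection{Open problems}
Lassalle \cite{Lassalle} conjectured that the coefficients of $L_{k,g}$ in the
$R_i$, and in the $Q_i$, are values of certain symmetric functions, up to
$\binom{k+1}{3}$ and other explicit factors. This was proved in
\cite{DolegaSniady}. He further conjectured that these functions are positive
in the monomial basis \cite[Conjectures 2 and 7]{Lassalle}. We do not prove
these two conjectures: our formula does not display the factor
$\binom{k+1}{3}$. It would also be interesting to relate our configurations
directly to the factorizations of Theorem \ref{theo:DFS}.

\subsection{Overview of the paper}
Section \ref{sec:paths} turns the Frobenius formula into an integral over
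paths. Section \ref{sec:toy} evaluates this integral in genus one. Section
\ref{sec:lemmas} contains the three lemmas which remove the signs in general.
Theorem \ref{theo:main} is proved in Section \ref{sec:proof}, and Theorem
\ref{theo:denominators} in Section \ref{sec:denominators}.

\section{Frobenius formula and paths}
\label{sec:paths}

The goal of this section is Proposition \ref{prop:paths} and its
generating-series form \eqref{eq:P}--\eqref{eq:S}.

\subsection{Frobenius formula}
From now on the $R_i$ are indeterminates, and $H(z)=z+O(z^{-1})$ is the formal
Laurent series in $z^{-1}$ determined by \eqref{eq:free}. The only external
result which our proofs need is the following form of the Frobenius formula
(\cite{Biane2003}; see also \cite[Theorem 1.2]{GouldenRattan}):
\begin{equation}
\label{eq:frobenius}
K_k=-\frac1k\,[z^{-1}]\,H(z)H(z-1)\cdots H(z-k+1).
\end{equation}
The coefficient of $z^{-1}$ is invariant under translations of $z$, so we may
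replace the product by $H(z)H(z+1)\cdots H(z+k-1)$.

Differentiating \eqref{eq:free} gives $H'=C(1/H)$. For a Laurent series $f$ in
$h^{-1}$ define
$$ \partial f=C(h^{-1})\frac{df}{dh},\qquad
\Res f=[h^{-1}]\frac{f(h)}{C(h^{-1})}. $$
Under the substitution $h=H(z)$ the derivation $\partial$ becomes $d/dz$, and
so $e^{\partial}$ becomes the shift $z\mapsto z+1$. The exponential series
converges because $\partial$ lowers the highest power of $h$. Moreover
$\Res f=[z^{-1}]f(H(z))$, by the change of variables in a formal residue.
Therefore
\begin{equation}
\label{eq:operator}
kK_k=-\Res\prod_{j=0}^{k-1}\big(e^{j\partial}h\big)
=-\Res\big[(h\,e^{\partial})^k\,1\big],
\end{equation}
where in the last expression $h$ acts by multiplication.

\subsection{Paths}
For non-negative integers $x_1,\dots,x_n$ put $X_0=0$ and
$X_i=x_1+\dots+x_i$, and define
\begin{equation}
\label{eq:W}
W(x_1,\dots,x_n)=-\int_{0<t_0<\dots<t_n<X_n}\;
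\prod_{i=0}^n\big(\lfloor t_i\rfloor-X_i\big)\;dt_0\cdots dt_n.
\end{equation}

\begin{proposition}
\label{prop:paths}
For every $k\geq1$,
$$ kL_k=\sum_{n\geq1}\ \sum_{\substack{x_1,\dots,x_n\geq1\\x_1+\dots+x_n=k}}
W(x_1,\dots,x_n)\;C_{x_1-1}\cdots C_{x_n-1}. $$
\end{proposition}
\begin{proof}
Expand the exponentials in \eqref{eq:operator}:
$$ (h\,e^\partial)^k\,1=\sum_{m_0,\dots,m_{k-1}\geq0}
h\frac{\partial^{m_{k-1}}}{m_{k-1}!}\cdots h\frac{\partial^{m_0}}{m_0!}\,1. $$
By \eqref{eq:C}, the term without any $\partial$ contributes
$-\Res h^k=kR_{k+1}$.

Consider a term with $n+1\geq1$ factors $\partial$, numbered $0,\dots,n$ in
the order in which they act. Let $j_i$ be the number of multiplications by $h$
performed before the factor number $i$. Thus $0\leq j_0\leq\dots\leq j_n<k$,
and $1/(m_0!\cdots m_{k-1}!)$ is the volume of the set of $t_0<\dots<t_n$ with
$\lfloor t_i\rfloor=j_i$ for all $i$.

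We have
$$ \partial h^w=w\sum_{x\geq1}C_{x-1}h^{w-x}. $$
For the factors numbered $0,\dots,n-1$ choose the summands indexed by
$x_1,\dots,x_n$, respectively. The factor number $i$ then acts on
$h^{j_i-X_i}$ and produces the scalar $j_i-X_i$. The last $\partial$ is
followed only by multiplications by $h$. Hence the division by $C(h^{-1})$ in
the definition of $\Res$ turns it into $d/dh$, which produces the scalar
$j_n-X_n$. The final power of $h$ is $k-X_n-1$, and it equals $-1$ exactly
when $X_n=k$. In particular $n\geq1$. Summing over $j_0,\dots,j_n$ gives
\eqref{eq:W}.
\end{proof}

Substitute $y_i=t_i-X_i-\frac12$ in \eqref{eq:W}, so that
$\lfloor t_i\rfloor-X_i=r(y_i)$. The domain of integration is given by
$y_0>-\frac12$, $y_n<-\frac12$, and $y_{i-1}<y_i+x_i$ for $1\leq i\leq n$.
Since $r$ vanishes on $(-\frac12,\frac12)$, we obtain
\begin{equation}
\label{eq:W2}
W(x_1,\dots,x_n)=
-\int_{\substack{y_0>0,\ y_n<0,\\ y_{i-1}<y_i+x_i\ (1\leq i\leq n)}}
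r(y_0)\cdots r(y_n)\;dy_0\cdots dy_n.
\end{equation}
One may picture a path which climbs from $0$ to $y_0$, jumps down by $x_1$,
climbs to $y_1$, jumps down by $x_2$, and so on.

\subsection{Generating series}
Let $c_1,c_2,\dots$ be independent indeterminates. The \emph{order} of a
monomial in them is its number of factors. We work with formal power series in
the $c_x$ whose coefficients are real numbers or piecewise polynomial
functions. Integrals and derivatives are taken coefficientwise, and identities
between functions are understood up to sets of measure zero. For instance
$r(-y)=-r(y)$. Sums over $x$ and $x'$ run over the positive integers.

Define
$$ S=\sum_{n\geq1}\ \sum_{x_1,\dots,x_n\geq1}W(x_1,\dots,x_n)\,
c_{x_1}\cdots c_{x_n}. $$
Let $P(y)$, for $y\in\R$, be the solution of
\begin{equation}
\label{eq:P}
P(y)=\one_{y>0}+\sum_x c_x\int_{-\infty}^{y+x}r(t)P(t)\,dt.
\end{equation}
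It is determined by induction on the order, and the coefficient of
$c_{x_1}\cdots c_{x_n}$ in $P(y)$ vanishes for $y<-X_n$. Thus every improper
integral below is, coefficientwise, an integral over a bounded set. Iterating
\eqref{eq:P} and comparing with \eqref{eq:W2} gives
\begin{equation}
\label{eq:S}
S=-\int_{-\infty}^0r(y)P(y)\,dy=\int_0^\infty r(b)P(-b)\,db.
\end{equation}

\section{Toy example: genus one}
\label{sec:toy}

Genus one corresponds to $n=1$ in Proposition \ref{prop:paths}. Writing
$a=y_0$ and $b=-y_1$ in \eqref{eq:W2}, we get
$$ W(k)=\iint_{\substack{a,b>0\\a+b<k}}r(a)\,r(b)\,da\,db. $$
This is the total weight of the blocks of the first kind on a single vertex of
length $k$. Now $r(a)$ counts the elements of $\{\frac12,\frac32,\dots\}$
below $a$, and exactly $s$ ordered pairs of such elements have sum $s$. Hence
$$ W(k)=\sum_{s=1}^{k-1}s\,\frac{(k-s)^2}{2}=\frac{k^2(k^2-1)}{24}, $$
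which is \eqref{eq:genus-one}.

For larger $n$ the integrand of \eqref{eq:W2}, including the minus sign in
front, is negative when it is non-zero and an odd number of
$y_1,\dots,y_{n-1}$ are negative. The next section deals with these signs.

\section{Combinatorial lemmas}
\label{sec:lemmas}

\subsection{Paths above zero and forests}
Let $\Phi(a)$, for $a\geq0$, be the solution of
\begin{equation}
\label{eq:Phi}
\Phi(a)=1+\sum_xc_x\int_x^{a+x}r(t)\Phi(t)\,dt.
\end{equation}
Again it is determined by induction on the order. Its coefficients are
continuous and piecewise polynomial, its term of order zero is $1$, and
\begin{equation}
\label{eq:Phi-prime}
\Phi(0)=1,\qquad \Phi'(a)=\sum_xc_x\,r(a+x)\,\Phi(a+x).
\end{equation}
A bar will denote the ring automorphism which replaces every $c_x$ by $-c_x$.
We put
$$ F(a,b)=\tfrac12\big(\Phi(a)\bPhi(b)+\bPhi(a)\Phi(b)\big). $$
This series is symmetric in $a$ and $b$, and it is the part of even order of
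$\Phi(a)\bPhi(b)$.

We shall use labeled enumeration in the following form. Fix $V$ as in Section
\ref{subsec:main}. Substitute $c_x=\sum_{v\in V:\,x_v=x}\epsilon_v$, where the
$\epsilon_v$ commute and $\epsilon_v^2=0$. For $U\subseteq V$, let
$\langle f\rangle_U$ be the resulting coefficient of $\prod_{v\in U}\epsilon_v$
in a series $f$. Products of series correspond to ordered decompositions of
$U$, and exponentials to set partitions of $U$. If $V$ has $\mu_x$ vertices of
length $x$, then
\begin{equation}
\label{eq:labels}
\langle f\rangle_V=\Big(\prod_x\mu_x!\Big)\,\Big[\prod_xc_x^{\mu_x}\Big]f.
\end{equation}
By the \emph{total weight} of a family of objects we mean the sum over their
discrete data of the integral of the weight over their free coordinates.

\begin{lemma}
\label{lem:forests}
For $a,b>0$ and $U\subseteq V$, the number $\langle F(a,b)\rangle_U$ is the
total weight of the $(a,b)$-forests with vertex set $U$. In particular, all
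coefficients of $F(a,b)$ are non-negative.
\end{lemma}
\begin{proof}
Put $T=\Phi'/\Phi$, so that $\Phi(a)=\exp\int_0^aT$. By \eqref{eq:Phi-prime},
$$ T(y)=\sum_xc_x\,r(y+x)\,\exp\int_y^{y+x}T(t)\,dt. $$
This is the recursion which decomposes a rooted tree into its root and the set
of subtrees attached to the root. By induction on $|U|$, therefore,
$\langle T(y)\rangle_U$ is the total weight of the rooted trees on $U$ which
satisfy condition \ref{enum:child} and have their root at position $y$, a tree
having weight $\prod_vr(y_v+x_v)$.

By symmetry we may assume that $a\geq b$. Then
$$ \Phi(a)\bPhi(b)=\exp\left(\int_0^b(T+\overline T)+\int_b^aT\right). $$
In $T+\overline T$ the trees of odd size cancel and those of even size are
counted twice. So the right-hand side counts forests with roots in $(0,a)$, in
which each tree rooted in $(0,b)$ has even size and carries a factor $2$.
Taking the part of even order imposes that the number of vertices is even. The
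last assertion follows from \eqref{eq:labels}.
\end{proof}

\subsection{Crossing zero}
Define
$$ c=\sum_xc_x,\qquad \Psi(a)=\int_0^ar(t)\Phi(t)\,dt,\qquad
A=\sum_xc_x\Psi(x). $$
Note that $\bA=-\sum_xc_x\bPsi(x)$. Applying the bar to \eqref{eq:Phi} gives
\begin{equation}
\label{eq:Phi-bar}
\sum_xc_x\bPsi(b+x)=1-\bA-\bPhi(b).
\end{equation}
Define also
\begin{align}
\label{eq:J}
J&=\sum_xc_x\iint_{\substack{a,b>0\\a+b<x}}r(a)\,r(b)\,F(a,b)\,da\,db,\\
\label{eq:D}
D&=A+\bA-A\bA-cJ.
\end{align}
The domain in \eqref{eq:J} is symmetric, so $F(a,b)$ may be replaced there by
$\Phi(a)\bPhi(b)$. Thus
\begin{equation}
\label{eq:J2}
J=\sum_xc_x\int_0^xr(a)\,\Phi(a)\,\bPsi(x-a)\,da.
\end{equation}

\begin{lemma}
\label{lem:crossing}
We have $(1-D)\,S=J$.
\end{lemma}
\begin{proof}
Let $P_0$ be the limit of $P(y)$ as $y\to0^+$. For $y>0$, equation
\eqref{eq:P} gives $P(y)=P_0+\sum_xc_x\int_x^{y+x}rP$. Given $P_0$, this
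equation has a unique solution on $(0,\infty)$, so
$$ P(y)=P_0\,\Phi(y)\qquad\text{for } y>0. $$
Let $y\to0^+$ in \eqref{eq:P} and split the integral at zero. By \eqref{eq:S}
we get $P_0=1-cS+AP_0$, that is,
\begin{equation}
\label{eq:first}
(1-A)\,P_0=1-cS.
\end{equation}

For a second relation, consider
$$ I=\int_0^\infty r(b)\,\bPhi(b)\,P(-b)\,db. $$
Substitute \eqref{eq:P} for $P(-b)$ and integrate over $b$ first:
$$ I=\sum_xc_x\int_{-\infty}^xr(t)\,P(t)\,\bPsi(x-t)\,dt. $$
By \eqref{eq:J2}, the range $t>0$ contributes $P_0J$. In the range $t<0$ put
$t=-b$. Since $r$ is odd, \eqref{eq:Phi-bar} shows that this range contributes
$$ -\int_0^\infty r(b)\,P(-b)\,\big(1-\bA-\bPhi(b)\big)\,db=-(1-\bA)\,S+I. $$
The two occurrences of $I$ cancel, leaving
\begin{equation}
\label{eq:second}
(1-\bA)\,S=P_0\,J.
\end{equation}
Multiplying \eqref{eq:second} by $1-A$ and using \eqref{eq:first}, we find
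$(1-A)(1-\bA)S=(1-cS)J$. By \eqref{eq:D} this is the claim.
\end{proof}

\subsection{Positivity of the series $D$}

\begin{lemma}
\label{lem:D}
With $\omega$ as in \eqref{eq:omega},
\begin{equation}
\label{eq:D2}
D=\sum_{x,x'}c_xc_{x'}\iint_{a,b>0}r(a)\,\omega_{x,x'}(a,b)\,F(a,b)\,da\,db.
\end{equation}
\end{lemma}
\begin{proof}
We write each of $A+\bA$, $-A\bA$ and $-cJ$ in the form
\begin{equation}
\label{eq:form}
\sum_{x,x'}c_xc_{x'}\iint_{a,b>0}r(a)\,\eta_{x,x'}(a,b)\,F(a,b)\,da\,db.
\end{equation}

For $w>0$, integrate the derivative of $s\mapsto\Phi(s)\bPhi(w-s)$ over
$(0,w)$, and replace $s$ by $w-s$ in one of the two resulting terms. Using
\eqref{eq:Phi-prime} and its image under the bar, we get
\begin{align*}
\Phi(w)-\bPhi(w)
&=\int_0^w\Big(\Phi'(s)\,\bPhi(w-s)-\bPhi{}'(s)\,\Phi(w-s)\Big)\,ds\\
&=2\sum_{x'}c_{x'}\int_0^wr(s+x')\,F(s+x',w-s)\,ds.
\end{align*}
Insert this into
$$ A+\bA=\sum_xc_x\int_0^xr(w)\big(\Phi(w)-\bPhi(w)\big)\,dw $$
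and change the variables to $a=s+x'$, $b=w-s$. This shows that $A+\bA$ has the
form \eqref{eq:form} with
$$ \eta^{(1)}_{x,x'}=2\,r(a+b-x')\,\one_{a>x'}\,\one_{a+b<x+x'}. $$

Next,
$$ -A\bA=\sum_{x,x'}c_xc_{x'}\int_0^{x'}\!\!\int_0^x
r(a)\,r(b)\,\Phi(a)\,\bPhi(b)\,db\,da. $$
Both $A\bA$ and $c_xc_{x'}$ are invariant under the bar. Averaging this
identity with its image under the bar therefore replaces $\Phi(a)\bPhi(b)$ by
$F(a,b)$. So $-A\bA$ has the form \eqref{eq:form} with
$$ \eta^{(2)}_{x,x'}=r(b)\,\one_{a<x'}\,\one_{b<x}. $$

Finally, by \eqref{eq:J}, the series $-cJ$ has this form with
$$ \eta^{(3)}_{x,x'}=-r(b)\,\one_{a+b<x}. $$

For $a<x'$ the sum of the three functions is $r(b)\,\one_{b<x<a+b}$. For
$a>x'$ it is $2r(a+b-x')\,\one_{a+b<x+x'}-r(b)\,\one_{a+b<x}$. In both cases
it agrees with \eqref{eq:omega}.
\end{proof}

\section{Proof of the main result}
\label{sec:proof}

We first record the result in the language of generating series.

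\begin{theorem}[The main result, for generating series]
\label{theo:series}
We have
$$ S=J+JD+JD^2+\cdots, $$
where $J$ and $D$ are given by \eqref{eq:J} and \eqref{eq:D2}. Both series
have non-negative coefficients. All monomials of $J$ have odd order, and all
monomials of $D$ have positive even order.
\end{theorem}
\begin{proof}
By Lemma \ref{lem:forests}, the series $F(a,b)$ has non-negative coefficients
and contains only monomials of even order. The weights in \eqref{eq:J} and
\eqref{eq:D2} are non-negative. This proves the assertions about $J$ and $D$.
Since $D$ has no constant term, the formula follows from Lemma
\ref{lem:crossing}.
\end{proof}

Together with Proposition \ref{prop:paths}, this already proves Conjecture
\ref{conj:GR}.

\begin{proof}[Proof of Theorem \ref{theo:main}]
By Proposition \ref{prop:paths}, we obtain $kL_k$ from $S$ by keeping the
monomials $c_{x_1}\cdots c_{x_n}$ with $x_1+\dots+x_n=k$ and substituting
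$c_1=1$, $c_2=0$ and $c_{m+1}=C_m$ for $m\geq2$. At most one such monomial
becomes $C_2^{s_2}C_3^{s_3}\cdots$, namely
$$ c_1^{s_0}c_3^{s_2}c_4^{s_3}\cdots,\qquad\text{where}\quad
n=s_0+l=k-(2s_2+3s_3+\cdots). $$
By Theorem \ref{theo:series}, its coefficient vanishes unless $n=2g-1$ for
some $g\geq1$. The condition $s_0\geq0$ then reads $l\leq2g-1$. Assume these
two conditions and let $V$ be as in the statement. By \eqref{eq:labels},
\begin{equation}
\label{eq:coefficient}
k\;s_0!\,s_2!\,s_3!\cdots\;[C_2^{s_2}C_3^{s_3}\cdots]L_k=\langle S\rangle_V.
\end{equation}
Lemma \ref{lem:forests}, with \eqref{eq:J} and \eqref{eq:D2}, shows that
$\langle J\rangle_U$ and $\langle D\rangle_U$ are the total weights of the
blocks on $U$ of the first and of the second kind, respectively. By Theorem
\ref{theo:series}, $\langle S\rangle_V$ is therefore the total weight of all
configurations on $V$.

We now replace the integrals by sums. Fix all the data of a configuration
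except its coordinates $\theta_1,\dots,\theta_{2g}$, and let the weight be
zero when the coordinates violate the defining conditions. The weight depends
only on how the numbers $\theta_i$ and $\theta_i\pm\theta_j$ ($i\neq j$)
compare with the elements of $\frac12\Z$. Cut $(0,\infty)^{2g}$ into cubes by
the hyperplanes $\theta_i\in\frac14\Z$. Cut each cube into $(2g)!$ open
simplices according to the relative order of the distances
$\delta_i\in(0,\frac14)$ from $\theta_i$ to $\frac12\Z$. On one cube, each
$\theta_i$ is a fixed element of $\frac12\Z$ plus or minus $\delta_i$, with a
fixed sign. Hence the weight is constant on each simplex.

Each simplex has volume $1/(16^g(2g)!)$. The odd multiples of $\frac1{16g}$
lie at exactly $2g$ different distances from $\frac12\Z$, and each of these
distances occurs once in every interval $(\frac j4,\frac{j+1}4)$ with
$j\in\Z$. So each simplex contains exactly one point whose coordinates are odd
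multiples of $\frac1{16g}$. These points are precisely the ones allowed in a
discrete configuration. Thus
$$ \langle S\rangle_V=\frac1{16^g\,(2g)!}\sum_{\mathcal B\text{ discrete}}
\wt(\mathcal B), $$
and \eqref{eq:coefficient} gives the stated formula.

It remains to decide when this sum is positive. If $l=0$, all vertices have
length $1$. Every block of the first kind then has weight zero, because
$r(a)r(b)\neq0$ forces $a+b\geq1$. If $l\geq1$, choose a vertex $i$ with
$x_i\geq3$. Consider the configurations made of a single block with additional
vertex $i$, in which $\frac12<b<\frac34$, $1<a<\frac54$, and the other $2g-2$
vertices are isolated roots with positions in $(\frac34,1)$. They have
positive weight, and their coordinates fill one of the cubes above. Hence the
sum is positive.
\end{proof}

As an illustration in genus two, direct integration gives $[c_1]J=0$,
$[c_3]J=3$, and
$$ [c_1^2]D=\tfrac54,\quad [c_1c_3]D=\tfrac{85}2,\quad
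[c_1^2c_3]J=\tfrac{145}4,\quad [c_1c_3^2]J=\tfrac{2077}6. $$
Theorem \ref{theo:series} then yields
$$ [C_2]L_5=\tfrac15\left(\tfrac{145}4+3\cdot\tfrac54\right)=8,\qquad
[C_2^2]L_7=\tfrac17\left(\tfrac{2077}6+3\cdot\tfrac{85}2\right)
=\tfrac{203}3, $$
in agreement with the values listed in the introduction.

\section{Denominators}
\label{sec:denominators}

In this section we prove Theorem \ref{theo:denominators}. The upper bound
comes from a cyclic symmetry which holds modulo $k$. For prime $k$, a cyclic
action was used in a similar spirit in \cite{DFS} to obtain congruences for
Kerov polynomials.

\subsection{The upper bound}
Fix $k$ and define a $\Z$-linear map on $\Z[\xi_0,\dots,\xi_{k-1}]$ by
$$ \Lambda\big(\xi_0^{m_0}\cdots\xi_{k-1}^{m_{k-1}}\big)
=\Res\prod_{j=0}^{k-1}\big(\partial^{m_j}h\big). $$
It takes values in $\Z[C_2,C_3,\dots]$, because both $C(t)$ and $1/C(t)$ have
coefficients in this ring. It is invariant under permutations of the $\xi_j$.
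By the Leibniz rule and the identity $\Res\partial f=0$, it vanishes on the
multiples of $Y=\xi_0+\dots+\xi_{k-1}$.

Put $Z=\sum_jj\,\xi_j$. The first equality in \eqref{eq:operator} says that
$kK_k=-\sum_{m\geq0}\Lambda(Z^m)/m!$. If $h$ is given degree one, then
$\partial$ lowers the degree by one and $\Res$ raises it by one. Hence
$\Lambda(Z^m)$ is homogeneous of degree $k+1-m$, and for $g\geq1$
\begin{equation}
\label{eq:Lambda}
k\,(2g)!\,L_{k,g}=-\Lambda(Z^{2g}).
\end{equation}

The cyclic substitution $\xi_j\mapsto\xi_{j+1}$, with indices modulo $k$,
sends $Z$ to $Z-Y+k\xi_0$. It follows that
$$ \Lambda(\xi_jZ^{2g-1})\equiv\Lambda(\xi_{j+1}Z^{2g-1})\pmod k $$
for all $j$. Consequently
$$ 2\Lambda(Z^{2g})=2\sum_{j=0}^{k-1}j\,\Lambda(\xi_jZ^{2g-1})
\equiv k(k-1)\,\Lambda(\xi_0Z^{2g-1})\equiv0\pmod k. $$
By \eqref{eq:Lambda}, the polynomial $2\,(2g)!\,L_{k,g}$ has integer
coefficients.

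\subsection{Sharpness}
Split the integral \eqref{eq:W} according to which of the $t_i$ have equal
integer parts. This writes $W$ as a rational linear combination, depending
only on $n$, of sums over $0\leq j_1<\dots<j_p<X_n$ of polynomials in
$j_1,\dots,j_p$ and $X_1,\dots,X_n$. Hence $W(x_1,\dots,x_n)$ is a polynomial
with rational coefficients in the non-negative integers $x_1,\dots,x_n$.

Let $n=2g-1$ and consider the polynomial
$$ u(M)=\sum_{i=1}^nW(M,\dots,M,M+2,M,\dots,M), $$
where $M+2$ stands in place number $i$. By Proposition \ref{prop:paths}, for
$M\geq3$ and $k=nM+2$ we have
$$ \big[C_{M+1}C_{M-1}^{2g-2}\big]L_{k,g}=\frac{u(M)}{k}. $$

We compute $u(0)$. In the summand number $i$ we have $X_j=0$ for $j<i$ and
$X_j=2$ for $j\geq i$. The integrand of \eqref{eq:W} vanishes unless
$\lfloor t_0\rfloor=1$. In that case all the $t_j$ lie in $[1,2)$ and the
integrand equals $(-1)^{n+1-i}$. Since $n$ is odd,
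$$ u(0)=-\frac1{(n+1)!}\sum_{i=1}^n(-1)^{n+1-i}=\frac1{(2g)!}. $$

Now let $M\geq3$ be any even multiple of the common denominator of the
coefficients of $u$. Then $m=u(M)-u(0)$ is an integer, $k$ is even, and
$$ \frac{u(M)}k=\frac{1+m\,(2g)!}{k\,(2g)!}. $$
The numerator is coprime to $2\,(2g)!$, which divides $k\,(2g)!$. So the
denominator of this fraction in lowest terms is a multiple of $2\,(2g)!$. By
the upper bound it equals $2\,(2g)!$. This completes the proof of Theorem
\ref{theo:denominators}. \qed

\end{document}
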